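\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\matri}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier coefficients for arbitrary Fuchsian groups]{On the Fourier coefficients of automorphic forms for arbitrary cofinite Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

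\begin{abstract}
We show that the normalized Fourier coefficients of an automorphic form for an arbitrary cofinite Fuchsian group are $O(|n|^{1/3-\delta})$, where $\delta>0$ is an absolute constant. This goes below the exponent $1/3$ of Good \cite{good} and of Bernstein and Reznikov \cite{br}. The proof combines counting bounds in hyperbolic geometry with a form of Vinogradov's method that needs no integer variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a cofinite discrete subgroup of $G=\SL(2,\R)$, containing $-I$ and acting on the upper half-plane $\H$. Suppose for the moment that $\infty$ is a cusp of width one, and write $e(x)=e^{2\pi ix}$. A holomorphic cusp form of weight $k$ then has an expansion
\begin{align}\label{hol}
f(z)=\sum_{n\geq1}c_nn^{(k-1)/2}e(nz).
\end{align}
Likewise, a square integrable Laplace eigenfunction or an Eisenstein series, with eigenvalue $s(1-s)$, can be written as
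\begin{align}\label{maass}
\phi(x+iy)=c_0(y)+\sum_{n\neq0}c_n\sqrt y\,K_{s-1/2}(2\pi|n|y)e(nx).
\end{align}
It is a classical problem to find exponents $\beta$ for which $c_n=O(|n|^{\beta+\ve})$. For cusp forms Hecke's argument gives $\beta=\frac12$. Arithmetic information leads much further. On congruence groups one has $\beta=0$ for holomorphic forms (Deligne \cite{deligne}) and $\beta=\frac7{64}$ for Maass forms (Kim and Sarnak \cite{kim}). On subgroups of finite index in $\SL(2,\Z)$ the Rankin-Selberg method gives $\beta=\frac3{10}$ (cf.\ \cite{selberg}).

For general $\Gamma$, Good \cite{good} obtained $\beta=\frac13$ in 1981, for holomorphic cusp forms of weight $k>2$. After work of Sarnak \cite{sarnak} and Petridis \cite{petridis}, the same exponent was reached for Maass cusp forms by Bernstein and Reznikov \cite{br}. A dynamical approach was introduced by Venkatesh \cite{venkatesh} and developed by Tanis and Vishe \cite{tv}. In the hands of Flaminio, Forni and Tanis \cite{fft} it again produced $\frac13$. Sarnak has suggested that $\beta=0$ may hold for every $\Gamma$ (cf.\ the introduction of \cite{br}), but to our knowledge no exponent below $\frac13$ has been proved in this generality. We prove such a bound here.

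\begin{thm}\label{thmA}
There is an absolute constant $\delta>0$ with the following property. Let $\Gamma$ be a cofinite group with a cusp of width one at infinity. Let $c_n$ be the coefficients in \eqref{hol} or \eqref{maass} of a holomorphic cusp form, of a square integrable Laplace eigenfunction, or of an Eisenstein series with $\Re s=\frac12$. Then
\begin{align*}
c_n=O\big(|n|^{1/3-\delta}\big)\qquad(n\neq0),
\end{align*}
where the implied constant depends on $\Gamma$ and on the form.
\end{thm}

In particular $\delta$ does not depend on the small eigenvalues of $\Gamma\backslash\H$. The theorem includes weight two, the residual eigenfunctions and the unitary Eisenstein series. As pointed out in \cite[\S1]{ms}, these are not covered by \cite{good} and \cite{br}.

We deduce Theorem \ref{thmA} from a bound on twisted integrals along long curves, which does not require $\Gamma$ to have cusps. For $\kappa,x\in\R$ and $y>0$ put
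\begin{align*}
u_\kappa(x)=\exp\matri{0}{x}{\kappa x}{0},\qquad a(y)=\matri{y^{1/2}}{0}{0}{y^{-1/2}}.
\end{align*}
The point $gu_\kappa(x)a(1/T)i$ traces out a horocycle if $\kappa=0$, a circle if $\kappa<0$, and a curve equidistant from a geodesic if $\kappa>0$. Its speed is comparable to $T$ when $|\kappa|\leq1$ and $T$ is large. The Sobolev norm $\|\cdot\|_{H^2}$ and the height function $Y(g)$ are defined in Section \ref{notation}; for cocompact $\Gamma$ we have $Y(g)=1$.

\begin{thm}\label{thmB}
There is an absolute constant $\delta_0>0$ with the following property. Let $\Gamma$ be cofinite and let $F$ be a smooth bounded function on $\Gamma\backslash G$ with $\|F\|_{H^2}<\infty$. Then, uniformly over all $g\in G$, $|\kappa|\leq1$, $0\leq\ell\leq1$ and $T\geq1$,
\begin{multline*}
\int_0^\ell F\big(gu_\kappa(x)a(1/T)\big)e(\pm Tx)\,dx\\
=O\Big(Y(g)\|F\|_{H^2}T^{-1/6-\delta_0}+\|F\|_{L^\infty}T^{-1/3-2\delta_0}\Big),
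\end{multline*}
where the implied constant depends only on $\Gamma$.
\end{thm}

For $\kappa=0$ this improves the rate $T^{-1/6}(\log T)^{1/2}$ of \cite{fft}. We record two further consequences. The first concerns the expansion of a form about an interior point. For Maass forms such expansions were studied by Reznikov \cite{rez}, who obtained the analogue of the exponent $\frac13$.

\begin{cor}\label{corC}
Let $f$ be a holomorphic cusp form of weight $k$ for a cofinite, possibly cocompact, group $\Gamma$, and write
\begin{align*}
f(z)=\Big(\frac{2i}{z+i}\Big)^k\sum_{n\geq0}b_n\Big(\frac{z-i}{z+i}\Big)^n.
\end{align*}
Then $b_n=O\big(n^{(k-1)/2+1/3-\delta_0}\big)$ for $n\geq1$.
\end{cor}

By conjugating $\Gamma$ one may replace $i$ with any point of $\H$. The second consequence lowers the exponent $\frac56$ found in \cite{fft} for the horocycle map.

\begin{cor}\label{corD}
Let $\Gamma$ be cocompact and $F\in C^\infty(\Gamma\backslash G)$. Then, uniformly over $p\in G$ and integers $N\geq1$,
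\begin{align*}
\sum_{j=0}^{N-1}F\big(pu_0(j)\big)=\int_0^NF\big(pu_0(t)\big)\,dt+O\big(\|F\|_{C^6}N^{5/6-\delta_0}\big).
\end{align*}
\end{cor}

Our starting point is the device that drives S\"odergren's work \cite{sod} on pieces of closed horospheres; cf.\ also \cite[Thm.\ 3.2]{iwa} and \cite{str}. There a thickened horosphere is folded into a fundamental domain, and its sheets are counted using only the discreteness of $\Gamma$. This yields a Rankin-Selberg type bound valid for every lattice, which is then combined with the Cauchy-Schwarz inequality.

We fold in the same way, but we apply the Cauchy-Schwarz inequality after folding, so that the sheets can interfere. The curve is cut into $J$ arcs of length $L=T/J$. Two typical sheets turn out to have an inner product of size $L^{-1/2}$, and so the square of the integral in Theorem \ref{thmB} is $O(J^{-1}+L^{-1/2})$. With $J=T^{1/3}$ this is Good's exponent. The step is akin to the use of Farey arcs by Bombieri and Iwaniec \cite{bi} and by Jutila \cite{jutila}.

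To go further we need cancellation among the inner products. Each sheet is described by a point $v=(\xi,b)$ in the plane, and the relevant phase is $L\Phi(v,v')$, where
\begin{align}\label{Phi}
\Phi(v,v')=\frac{(b'-b)^2}{\xi'-\xi}.
\end{align}
The points have spacing about $J^{-1/2}$, while $L$ is nearly $J^2$. For a general group we know nothing about their positions at the scale $1/L$. The main new ingredient, Theorem \ref{vino}, shows that this does not matter: there is cancellation for \emph{any} two separated sets, at any frequency which is a power $\geq1$ of the inverse spacing. Its proof adapts Vinogradov's method for zeta sums (cf.\ \cite[Ch.\ VI]{tit} and \cite[\S8.5]{ik}). From that method we take the double application of H\"older's inequality and the treatment of power sums by means of nested intervals.

\vspace{5pt}

The saving is very small. Our argument gives $\delta=\delta_0=10^{-21}$ (cf.\ Remark \ref{value}), and we have not tried to optimize it. Thus we show that $\frac13$ is not the true exponent, but the question whether $\beta=0$ holds for all $\Gamma$ remains open.

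\section{Preliminaries}

\subsection{Notation}\label{notation}

We fix a Haar measure on $G$, normalized in Section \ref{counting}, and a measurable fundamental domain $\F\subset G$ for $\Gamma$. The norm $\|F\|_{H^2}$ is the sum of the norms $\|DF\|_{L^2(\Gamma\backslash G)}$, where $D$ runs over the monomials of degree $\leq2$ in a fixed basis of left invariant vector fields. We write $\|g\|$ for the Euclidean norm of a matrix $g\in G$, so that $\|g\|^2=2\cosh d(i,gi)$.

Choose representatives of the inequivalent cusps of $\Gamma$, and let $A_j\in G$ map the $j$th of them to a cusp of width one at infinity. The invariant height function is
\begin{align*}
\Y_\Gamma(z)=\max_j\max_{\gamma\in\Gamma}\Im A_j\gamma z,
\end{align*}
cf.\ \cite[\S2.3]{sod}. If $\Gamma$ is cocompact we set $\Y_\Gamma=0$. In both cases we put $Y(g)=1+\Y_\Gamma(gi)$.

A subset of the plane is called \emph{$\rho$-separated} if its distinct points have distance at least $\rho$. All squares are half-open and have sides parallel to the axes.

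\subsection{Three auxiliary lemmas}

Let $U$ be a unit square and $q$ a positive integer. Subdivide $U$ into squares of side $q^{-i}$, and let $Q_i(w)$ be the one that contains the point $w$.

\begin{lem}\label{nested}
Let $H$ be a bounded measurable function on $U$, and let $H_i(w)$ be its average over $Q_i(w)$. Then, for all positive integers $k,n,r$,
\begin{align*}
\Big|\int_UH(w)\,dw\Big|^{kn}\leq\int_U\prod_{i=r}^{r+n-1}|H_i(w)|^k\,dw.
\end{align*}
\end{lem}

\begin{proof}
By Jensen's inequality, the average of $|H_{i+1}|^p$ over $Q_i(w)$ is at least $|H_i(w)|^p$ for $p\geq1$. Moreover the functions $H_j$ with $j\leq i$ are constant on $Q_i(w)$. Hence the right hand side does not increase when the largest index occurring in the product is lowered by one. We repeat this until all indices are zero.
\end{proof}

Next let $\mathbf f=(f_1,\ldots,f_D)$ be a list of distinct non-constant monomials in two variables. Define $P:(\R^2)^{2D}\to\R^D$ by
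\begin{align}\label{P}
P(\mathbf y)=\mathbf f(y_1)+\cdots+\mathbf f(y_D)-\mathbf f(y_{D+1})-\cdots-\mathbf f(y_{2D}).
\end{align}

\begin{lem}\label{poly}
Some $D\times D$ minor $\mathcal J$ of the Jacobian matrix of $P$ is a non-zero polynomial. Let $c=1/\max(1,\deg\mathcal J)$ and let $\mathcal K\subset\R^{4D}$ be a cube. Then, for all $q\geq1$ and all measurable $E\subset\R^D$,
\begin{align*}
&(i)\quad\big|\{\mathbf y\in\mathcal K: |\mathcal J(\mathbf y)|<1/q\}\big|=O(q^{-c}),\\
&(ii)\quad\big|\{\mathbf y\in\mathcal K: |\mathcal J(\mathbf y)|\geq1/q,\ P(\mathbf y)\in E\}\big|=O(q|E|).
\end{align*}
The implied constants depend only on $\mathbf f$ and $\mathcal K$.
\end{lem}

\begin{proof}
No non-trivial linear combination of the $f_j$ is constant. Hence the first partial derivatives of $\mathbf f$, taken at all points of $\R^2$, span $\R^D$. Choosing a basis among them we obtain points $y_1,\ldots,y_D$ and a minor which does not vanish there. Part $(i)$ is the standard sublevel set estimate for polynomials; see e.g.\ \cite{cw}. For $(ii)$, fix all variables except the $D$ variables corresponding to the minor. By B\'ezout's theorem each fibre of the resulting map $\R^D\to\R^D$ has $O(1)$ points with $\mathcal J\neq0$. The change of variables formula now gives the bound.
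\end{proof}

Finally we quote the double large sieve of Bombieri and Iwaniec.

\begin{lem}[{\cite[Lemma 2.4]{bi}}]\label{dls}
Let $\mu,\mu'$ be finitely supported positive measures on $\R^D$ of total mass at most one, supported in $\prod_j[-R_j,R_j]$ and $\prod_j[-R_j',R_j']$ respectively. Then
\begin{align*}
\Big|\iint e(\mathbf x\cdot\mathbf x')\,d\mu(\mathbf x)\,d\mu'(\mathbf x')\Big|^2\ll_D
\sup_{\mathcal B}\mu(\mathcal B)\,\sup_{\mathcal B'}\mu'(\mathcal B')\prod_{j=1}^D(1+R_jR_j'),
\end{align*}
where $\mathcal B$ and $\mathcal B'$ run over all boxes with side lengths $1/R_j'$ and $1/R_j$ respectively.
\end{lem}

\section{Counting bounds for orbits and sheets}\label{counting}

In this section all implied constants depend only on $\Gamma$. The first two lemmas are well known.

\begin{lem}\label{orbit}
For all $g,h\in G$ and $R\geq1$,
\begin{align*}
\#\{\gamma\in\Gamma:\|h\gamma g\|\leq R\}=O\big(Y(g)R^2\big).
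\end{align*}
\end{lem}

\begin{proof}
Put $z=gi$. The unit discs about the points $\gamma z$ in question lie in a disc of area $O(R^2)$. They overlap with multiplicity at most $\#\{\gamma: d(z,\gamma z)\leq2\}$. This number is bounded on compact subsets of $\Gamma\backslash\H$. If $\Y_\Gamma(z)$ is large then only the stabilizer of the corresponding cusp contributes to it (cf.\ \cite[Lemma 2.4]{sod}), and the number is $O(\Y_\Gamma(z))$.
\end{proof}

\begin{lem}\label{excursion}
Assume that $\infty$ is a cusp of width one. If $0<y\leq1$ and $H\geq2$, then the set of $x\in[0,1]$ with $\Y_\Gamma(x+iy)>H$ has measure $O(1/H)$.
\end{lem}

\begin{proof}
Suppose that $\Im A_j\gamma(x+iy)>H$, and let $(c,d)$ be the lower row of $A_j\gamma$. Then $0<|c|<(Hy)^{-1/2}$ and $|x+d/c|<|c|^{-1}\sqrt{y/H}$. By \cite[Lemmas 2.3 and 3.5]{sod} we have $|c|\gg1$, and there are $O(X^2)$ such rows with $|c|\leq X$ and $d/c=O(1)$. The lemma follows by summing over dyadic ranges of $|c|$.
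\end{proof}

We now describe the thickened curve. Fix $g\in G$, $|\kappa|\leq1$ and $J\geq4$, and abbreviate $u(t)=u_{\kappa/J^2}(t)$. Then
\begin{align}\label{comm}
u_\kappa(x)a(1/J)=a(1/J)u(Jx).
\end{align}
Let $V=[-\frac12,\frac12)\times[1,2)$. For $v=(\xi,b)$ and $t\in\R$ put
\begin{align*}
\tau_v=\matri{1/b}{0}{\xi/b}{b},\qquad p(t,v)=ga(1/J)u(t)\tau_v^{-1}.
\end{align*}
The matrices $\tau_v$ fix the boundary point $0$, and $t\mapsto u(t)0$ is injective on $[0,J]$. Hence $p(t,v)$ is injective on $[0,J]\times V$. We call its image $\RR$, and denote the coordinates of a point $p\in\RR$ by $t(p)$ and $v(p)$.

In these coordinates the Haar measure is $\varrho(v)\,dt\,dv$ with $\varrho>0$. Indeed, the density is independent of $t$ and $g$ by left invariance. It is independent of $\kappa$ and $J$ because the generators of the groups $u_\kappa$ agree modulo lower triangular matrices. We normalize the Haar measure so that $\int_V\varrho=1$.

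For $p\in G$, the elements $\gamma\in\Gamma$ with $\gamma p\in\RR$ will be called the \emph{sheets over $p$}. To a sheet we attach the point $v_\gamma=(\xi_\gamma,b_\gamma)=v(\gamma p)$. Let $E(p)$ be the number of ordered pairs $(\gamma,\gamma')$ of sheets over $p$ with $|v_\gamma-v_{\gamma'}|\leq2J^{-1/2}$. Part $(i)$ of the next lemma corresponds to the separation of cusps in \cite[Lemma 3.5]{sod}.

\begin{lem}\label{sheets}
$(i)$ For all $p\in G$ and $\xi_0\in\R$, there are $O(Y(g))$ sheets over $p$ with $|\xi_\gamma-\xi_0|\leq1/J$.

$(ii)$ We have $\int_\F E(p)\,dp=O(Y(g)J)$.
\end{lem}

\begin{proof}
If $\gamma p=p(t,v)$, then $p^{-1}\gamma^{-1}g=\tau_va(J)u_\kappa(-t/J)$ by \eqref{comm}. Thus
\begin{align*}
a(1/J)\matri{1}{0}{-\xi_0}{1}p^{-1}\gamma^{-1}g=\matri{1/b}{0}{J(\xi-\xi_0)/b}{b}u_\kappa(-t/J).
\end{align*}
This matrix is bounded when $|\xi-\xi_0|\leq1/J$, and so $(i)$ follows from Lemma \ref{orbit}.

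By unfolding, the integral in $(ii)$ is the sum over $\sigma\in\Gamma$ of the measure of the set of $p(t,v)\in\RR$ for which $\sigma p(t,v)=p(t',v')\in\RR$ with $|v-v'|\leq2J^{-1/2}$. Put $x=t/J$ and $x'=t'/J$. Then the equation $\sigma p(t,v)=p(t',v')$ reads
\begin{align}\label{return}
g^{-1}\sigma g\,u_\kappa(x)=u_\kappa(x')\matri{b'/b}{0}{c}{b/b'},\qquad c=\frac{J(\xi-\xi')}{bb'}.
\end{align}
Here $|c|\leq2J^{1/2}$ and $\|g^{-1}\sigma g\|\ll1+|c|$. By Lemma \ref{orbit} the range $|c|\leq1$ contributes $O(Y(g)J)$.

Now let $1\leq C\leq 2J^{1/2}$ and consider the range $C<|c|\leq2C$. It involves $O(Y(g)C^2)$ elements $\sigma$. Fix one of them. The quadratic form $\mathcal N(w)=w_2^2-\kappa w_1^2$ on column vectors is preserved by $u_\kappa$. Let $e_1,e_2$ be the standard basis and put
\begin{align*}
\psi(x)=\mathcal N\big(g^{-1}\sigma g\,u_\kappa(x)e_2\big).
\end{align*}
The derivative of $u_\kappa(x)e_2$ is $u_\kappa(x)e_1$. Hence \eqref{return} implies
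\begin{align*}
\psi(x)=(b/b')^2=1+O(J^{-1/2}),\qquad|\psi'(x)|=2|c|b/b'\geq C.
\end{align*}
Moreover $\psi'''=4\kappa\psi'$, so $\psi$ has at most two intervals of monotonicity in $[0,1]$. Therefore $x$ is confined to a set of measure $O(J^{-1/2}/C)$, and $t$ to a set of measure $O(J^{1/2}/C)$. The range thus contributes $O(Y(g)CJ^{1/2})$. Summing over $C=1,2,4,\ldots$ we obtain $(ii)$.
\end{proof}

\section{Vinogradov type bounds for separated sets}

This section is independent of $\Gamma$. Recall the definition \eqref{Phi} of $\Phi$. Let $U=[0,1)^2$ and $U'=U+(2,\nu)$, where $|\nu|\leq2$.

\begin{thm}\label{vino}
For every integer $K\geq1$ there is a number $\eta=\eta(K)\in(0,1)$ with the following property. Let $B\geq1$ and $B\leq\lambda\leq B^K$. Let $\A\subset U$ and $\A'\subset U'$ be $1/B$-separated sets, and let $|\alpha_v|,|\alpha'_{v'}|\leq1$. Then
\begin{align*}
\sum_{v\in\A}\sum_{v'\in\A'}\alpha_v\alpha'_{v'}e\big(\lambda\Phi(v,v')\big)=O\big(B^{4-\eta}\big),
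\end{align*}
where the implied constant depends only on $K$.
\end{thm}

\begin{remark}
For the phase $v\cdot v'$ the statement would be false: take both sets in $B^{-1}\Z^2$ and $\lambda=B^2$. The proof uses the fact that $\Phi$ is not a finite sum of products of a function of $v$ and a function of $v'$. The next lemma exhibits this.
\end{remark}

\begin{lem}\label{normal}
Let $w_0=(\xi_0,b_0)\in U$, $w_0'=(\xi_0',b_0')\in U'$ and $\Delta=\xi_0'-\xi_0\in[1,3]$. There are smooth coordinates $\varphi(v)=(s,t)$ on $U$ and $\varphi'(v')=(s',t')$ on $U'$, vanishing at $w_0$ and $w_0'$, such that
\begin{align}\label{normalform}
\Phi(v,v')=\Delta\,\frac{t^2s'-2tt'+st'^2}{1-ss'}+\Phi_1(v)+\Phi_2(v')
\end{align}
for some functions $\Phi_1,\Phi_2$. The maps $\varphi,\varphi'$ are injective, their first derivatives are $O(1)$, and their Jacobian determinants are $\gg1$ in absolute value. The implied constants are absolute.
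\end{lem}

\begin{proof}
Let $\mathcal L$ be the affine function with $\mathcal L(\xi_0)=b_0$ and $\mathcal L(\xi_0')=b_0'$. Put $\tilde b=b-\mathcal L(\xi)$ and $\tilde b'=b'-\mathcal L(\xi')$. If $\sigma=O(1)$ is the slope of $\mathcal L$, then
\begin{align*}
\Phi(v,v')=\frac{(\tilde b'-\tilde b)^2}{\xi'-\xi}+2\sigma(\tilde b'-\tilde b)+\sigma^2(\xi'-\xi).
\end{align*}
The numbers $p=\xi_0'-\xi$ and $p'=\xi'-\xi_0$ lie in $[1,3]$, and $\xi'-\xi=p+p'-\Delta$. Define
\begin{align*}
s=\frac{\Delta-p}{p},\qquad t=\frac{\tilde b}{p},\qquad s'=\frac{\Delta-p'}{p'},\qquad t'=\frac{\tilde b'}{p'}.
\end{align*}
These coordinates have the stated properties; the Jacobian determinants are $\Delta/p^3$ and $-\Delta/p'^3$. Furthermore $1-ss'=\Delta(\xi'-\xi)/(pp')$. It follows that
\begin{align*}
\frac{\tilde b\tilde b'}{\xi'-\xi}=\frac{\Delta tt'}{1-ss'},\qquad
\frac{\tilde b^2}{\xi'-\xi}-\frac{\tilde b^2}{p}=\frac{\Delta t^2s'}{1-ss'},\qquad
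\frac{\tilde b'^2}{\xi'-\xi}-\frac{\tilde b'^2}{p'}=\frac{\Delta st'^2}{1-ss'},
\end{align*}
which gives \eqref{normalform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vino}]
All implied constants in this proof depend only on $K$, and we may assume that $B$ is large. We replace $B$ by the power of two in $[2B,4B)$, so that now $B/4\leq\lambda\leq B^K$. Subdivide $U$ and $U'$ into squares of side $1/B$. Each of them contains at most one of our points. After adding points with coefficient zero, each contains exactly one. For $w\in U\cup U'$ let $[w]$ denote the point which lies in the same small square as $w$. We have to show that
\begin{align*}
S:=\int_{U'}\int_U\alpha_{[w]}\alpha'_{[w']}e\big(\lambda\Phi([w],[w'])\big)\,dw\,dw'=O(B^{-\eta}).
\end{align*}

Put
\begin{align*}
r=2K,\qquad M=12r,\qquad D=3M,\qquad N=4DM,
\end{align*}
and let $q$ be the largest power of two with $q^{r(2M+1)}\leq\lambda$. Then
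\begin{align}\label{q}
q^{r(2M+1)}\leq\lambda\ll q^{r(2M+1)},\qquad B\geq\lambda^{1/K}\geq q^{4M+2}.
\end{align}
The $2M$ integers $i$ with $r\leq i<r+2M$ will be called \emph{levels}.

\vspace{5pt}
\emph{Step 1. H\"older's inequality.}
Choose $w_0\in U$ uniformly at random. Given $w_0$, choose independently, for each level $i$, $2D$ uniformly distributed points of $Q_i(w_0)$. On each level give the sign $+1$ to the first $D$ points and $-1$ to the others. This defines random points $w_1,\ldots,w_N$ and signs $\epsilon_1,\ldots,\epsilon_N$ with sum zero. Let $w_0',w_1',\ldots,w_N'$ be an independent family constructed in the same way in $U'$.

For fixed $w'$ we apply Lemma \ref{nested}, with $k=2D$ and $n=2M$, to the integral over $w$. We expand each factor $|H_i|^{2D}=H_i^D\overline{H_i}^{\,D}$ and then integrate over $w'$. This gives
\begin{align*}
|S|^N&\leq\int_{U'}\Big|\int_U\alpha_{[w]}e\big(\lambda\Phi([w],[w'])\big)\,dw\Big|^Ndw'\\
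&\leq\mathbb E\,\Big|\int_{U'}e\Big(\lambda\sum_{l=1}^N\epsilon_l\Phi([w_l],[w'])\Big)\,dw'\Big|.
\end{align*}
We raise this to the power $N$, use Jensen's inequality, and apply Lemma \ref{nested} to the integral over $w'$. The result is
\begin{align}\label{holder}
|S|^{N^2}\leq\mathbb E\,e\Big(\lambda\sum_{l=1}^N\sum_{l'=1}^N\epsilon_l\epsilon_{l'}\Phi([w_l],[w_{l'}'])\Big).
\end{align}
From now on we condition on $w_0$ and $w_0'$, and all bounds will be uniform in these two points. The remaining $2N$ points are then independent.

\vspace{5pt}
\emph{Step 2. Passing to power sums.}
We use the coordinates of Lemma \ref{normal}. The terms $\Phi_1$ and $\Phi_2$ cancel in \eqref{holder}, since $\sum\epsilon_l=0$. By \eqref{q}, each square $Q_i(w_0)$ and $Q_i(w_0')$ is a union of small squares. Hence the coordinates of $[w_l]$ and $[w_l']$ are $O(q^{-i})$ on level $i$, and in particular they are always $O(q^{-r})$. Write
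\begin{align*}
\sum_{m=0}^{M-1}(ss')^m(t^2s'-2tt'+st'^2)=\sum_{j=1}^Dk_jf_j(s,t)f_j'(s',t'),
\end{align*}
where $k_j\in\{1,-2\}$ and the three pairs $(f_j,f_j')$ belonging to $m$ are
\begin{align*}
(s^mt^2,\,s'^{m+1}),\qquad(s^mt,\,s'^mt'),\qquad(s^{m+1},\,s'^mt'^2).
\end{align*}
The monomials $f_j$ are distinct and non-constant, and so are the $f_j'$. Their degrees $d_j$ and $d_j'$ satisfy
\begin{align}\label{degrees}
m+1\leq d_j,d_j'\leq M+1,\qquad d_j+d_j'\leq2m+3.
\end{align}
Put
\begin{align*}
X_j=\sum_{l=1}^N\epsilon_lf_j\big(\varphi([w_l])\big),\qquad X_j'=\sum_{l=1}^N\epsilon_lf_j'\big(\varphi'([w_l'])\big).
\end{align*}
Then $X_j=O(q^{-rd_j})$ and $X_j'=O(q^{-rd_j'})$. The terms with $m\geq M$ in the geometric series for $(1-ss')^{-1}$ contribute $O(\lambda q^{-r(2M+2)})$ to the phase in \eqref{holder}. Thus this phase equals
\begin{align}\label{phase}
\lambda\Delta\sum_{j=1}^Dk_jX_jX_j'+O(q^{-r}).
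\end{align}

\vspace{5pt}
\emph{Step 3. The distribution of the power sums.}
Let $\mathbf y_i\in(\R^2)^{2D}$ be the list of the points $q^i\varphi(w_l)$ on level $i$. Note that here we use $w_l$ and not $[w_l]$. By Lemma \ref{normal}, $\mathbf y_i$ has a bounded density supported in a fixed cube. Let $Z_{i,j}$ be the contribution of level $i$ to $X_j$, and let $P$ be the map \eqref{P}. Since $[w]=w+O(1/B)$, we have
\begin{align}\label{level}
q^{id_j}Z_{i,j}=P_j(\mathbf y_i)+O(q^i/B)=P_j(\mathbf y_i)+O(q^{-d_j}).
\end{align}
In the last step we used \eqref{q} and $i+d_j\leq r+3M\leq4M$.

Let $\mathcal E$ be the event that $|\mathcal J(\mathbf y_i)|\geq1/q$ on all levels. By Lemma \ref{poly}$(i)$ its complement has probability $O(q^{-c})$. We claim that for every box $\mathcal B\subset\R^D$ with side lengths $\ell_jq^{-rd_j}$,
\begin{align}\label{flat}
\operatorname{Prob}\big(\mathcal E\text{ and }(X_1,\ldots,X_D)\in\mathcal B\big)\ll q^{2M}\prod_{j=1}^D\max\big(\ell_j,q^{-2Md_j}\big).
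\end{align}
By a covering argument it is enough to treat the case $\ell_j=q^{-2Md_j}$. Let $(z_j)$ be the centre of $\mathcal B$. We have $Z_{i,j}=O(q^{-id_j})$ on every level. Hence $(X_j)\in\mathcal B$ implies that, for each level $i$,
\begin{align}\label{partial}
Z_{r,j}+\cdots+Z_{i,j}=z_j+O\big(q^{-(i+1)d_j}\big),\qquad j=1,\ldots,D.
\end{align}
Suppose that the points on the levels $r,\ldots,i-1$ are given. Then \eqref{level} and \eqref{partial} confine $P(\mathbf y_i)$ to a box with side lengths $O(q^{-d_j})$. By Lemma \ref{poly}$(ii)$, the conditional probability that this happens and that $|\mathcal J(\mathbf y_i)|\geq1/q$ is $O(q\prod_jq^{-d_j})$. Multiplying these bounds over the $2M$ levels we obtain \eqref{flat}.

In the same way we define an event $\mathcal E'$ for the points in $U'$, and obtain \eqref{flat} for $(X_j')$, with $d_j'$ in place of $d_j$.

\vspace{5pt}
\emph{Step 4. The double large sieve.}
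Let $\mu$ be the distribution of $(X_j)$ restricted to $\mathcal E$, and let $\mu'$ be that of $(\lambda\Delta k_jX_j')$ restricted to $\mathcal E'$. Both measures are finitely supported. By \eqref{phase} and independence, the conditional expectation in \eqref{holder} equals $\Sigma+O(q^{-c})$, where
\begin{align*}
\Sigma=\iint e(\mathbf x\cdot\mathbf x')\,d\mu(\mathbf x)\,d\mu'(\mathbf x').
\end{align*}
Put $\Lambda_j=\lambda q^{-r(d_j+d_j')}$. From \eqref{q} and \eqref{degrees} we get $1\leq\Lambda_j\ll q^{2Mr}$. We apply Lemma \ref{dls} with $R_j\asymp q^{-rd_j}$ and $R_j'\asymp\lambda q^{-rd_j'}$. For both families of boxes, \eqref{flat} applies with $\ell_j\asymp\Lambda_j^{-1}$. Hence
\begin{align*}
|\Sigma|^2\ll q^{4M}\prod_{j=1}^D\Theta_j,\qquad
\Theta_j=\Lambda_j\max\big(\Lambda_j^{-1},q^{-2Md_j}\big)\max\big(\Lambda_j^{-1},q^{-2Md_j'}\big).
\end{align*}

For the $3r$ indices $j$ with $m<r$ we use only $\Theta_j\leq\lambda$. If $m\geq r$ then $d_j,d_j'\geq r$, and so $\Theta_j\ll\Lambda_j^{-1}\leq1$. Among these there are $15r$ indices with $r\leq m<M/2$. For them $d_j+d_j'\leq M+1$, and thus $\Lambda_j\geq q^{rM}\gg\lambda^{1/3}$. Since $q^{4M}\leq\lambda$ and $r\geq2$, we conclude that
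\begin{align*}
|\Sigma|^2\ll\lambda^{1+3r-5r}\leq\lambda^{-3}.
\end{align*}
Therefore $|S|^{N^2}\ll q^{-c}$. As $q\gg B^{1/(r(2M+1))}$, the theorem holds with
\begin{equation}\label{eta}
\eta=\frac{c}{r(2M+1)N^2}.\qedhere
\end{equation}
\end{proof}

\section{A mean square bound}

Fix a smooth function $\omega\geq0$ with support in $(-\frac14,\frac14)$ and integral one. For $v=(\xi,b)$ define
\begin{align*}
\theta_v(x)=\frac{b^2x}{1-\xi x}.
\end{align*}
This is the M\"obius transformation inverse to $\tau_v$. For $L\geq1$ and $v,v'\in V$ we consider the inner product
\begin{align*}
\GG(v,v')=\int_\R\omega(x)e\big(L(\theta_v(x)-\theta_{v'}(x))\big)\,dx.
\end{align*}
All implied constants in this section are absolute.

\begin{lem}\label{gram}
If $\xi\neq\xi'$ then
\begin{align*}
\GG(v,v')=\frac{W(v,v')}{\sqrt{L|\xi'-\xi|}}\,e\big(L\Phi(v,v')\big)+O\Big(\frac1{L|\xi'-\xi|}\Big).
\end{align*}
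Here $W$ is a smooth function which vanishes unless $|b'-b|\leq|\xi'-\xi|$, and which satisfies $W=O(1)$ and $\nabla W=O(|\xi'-\xi|^{-1})$.
\end{lem}

\begin{proof}
Put $h=\xi'-\xi$ and $\sigma=(b-b')/h$, and write $\theta_v-\theta_{v'}=h\psi$. Since the derivative of $\theta_v$ is $b^2(1-\xi x)^{-2}$, we have
\begin{align*}
\psi'(x)=A(x)\big(\sigma(1-\xi x)-bx\big),\qquad A(x)=\frac{b(1-\xi'x)+b'(1-\xi x)}{(1-\xi x)^2(1-\xi'x)^2}.
\end{align*}
On $[-1,1]$ the function $A$ is $\asymp1$ and has bounded derivatives of each order.

If $|\sigma|\geq\frac34$ then $|\psi'|\gg|\sigma|$ on the support of $\omega$. Integration by parts then gives the assertion with $W=0$. If $|\sigma|\leq1$ then $b+\sigma\xi\in[\frac12,\frac52]$, and the only possible critical point in $[-1,1]$ is $x^*=\sigma/(b+\sigma\xi)$. It is uniformly non-degenerate. The method of stationary phase gives the stated formula with phase $Lh\psi(x^*)$ and
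\begin{align*}
W=\omega(x^*)\big(A(x^*)(b+\sigma\xi)\big)^{-1/2}e\big(-\tfrac18\operatorname{sgn}h\big),
\end{align*}
which is read as zero when $\omega(x^*)=0$. For either sign of $h$ this is a smooth function of $v,v',\sigma$ which vanishes for $|\sigma|\geq\frac34$, and $\nabla\sigma=O(1/|h|)$. Finally, on the support of $W$ we have $b/(1-\xi x^*)=b'/(1-\xi'x^*)=b+\sigma\xi$. Therefore
\begin{equation*}
h\psi(x^*)=(b-b')x^*(b+\sigma\xi)=(b-b')\sigma=\Phi(v,v').\qedhere
\end{equation*}
\end{proof}

Let $\eta=\eta(4)$ be the constant from Theorem \ref{vino}, and put $\eta_1=\eta/48$.

\begin{prop}\label{meansquare}
Let $Y\geq1$ and $4\leq J\leq L\leq J^2$. Let $(v_\gamma)$ be a finite family of points of $V$, with at most $Y$ members in any vertical strip of width $2/J$. Let $E$ be the number of ordered pairs $(\gamma,\gamma')$ with $|v_\gamma-v_{\gamma'}|\leq2J^{-1/2}$. Then, uniformly over all coefficients $|\alpha_\gamma|\leq1$,
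\begin{align*}
\int_\R\omega(x)\Big|\sum_\gamma\alpha_\gamma e\big(L\theta_{v_\gamma}(x)\big)\Big|^2dx=O\Big(Y^2J+L^{-1/2}J^{1-\eta_1}\big(Y^2J+E\big)\Big).
\end{align*}
\end{prop}

\begin{proof}
The family has $O(YJ)$ members, so we may assume that $J$ is large. The left hand side equals $\sum_{\gamma,\gamma'}\alpha_\gamma\overline{\alpha_{\gamma'}}\GG(v_\gamma,v_{\gamma'})$. As $|\GG|\leq1$, the pairs with $|\xi_\gamma-\xi_{\gamma'}|\leq1/J$ contribute $O(Y^2J)$, and we discard them. By Lemma \ref{gram} we have, for every $\gamma$ and every $h\in[1/J,1]$,
\begin{align}\label{row}
\sum_{\gamma':\ 1/J<|\xi_\gamma-\xi_{\gamma'}|\leq h}|\GG(v_\gamma,v_{\gamma'})|\ll YJL^{-1/2}h^{1/2}.
\end{align}

Put $\rho=\lceil J^{\eta/24}\rceil^{-1}$, so that $\rho^{1/2}\asymp J^{-\eta_1}$. Divide the plane into squares of side $J^{-1/2}$. Call $\gamma$ \emph{crowded} if the square containing $v_\gamma$ holds more than $Y/\rho$ members of the family. At most $\rho E/Y$ indices are crowded. By \eqref{row}, the pairs which involve a crowded index contribute $O(\rho EJL^{-1/2})$. We remove the crowded indices. The rest of the family is a union of $O(Y/\rho)$ sets, each of which is $J^{-1/2}$-separated.

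Next we divide $V$ into $\rho^{-4}$ squares of side $\rho^2$. For a pair of these squares let $\Delta$ be the horizontal distance between their centres. By \eqref{row}, the pairs of squares with $\Delta\leq\rho$ contribute $O(Y^2J^2L^{-1/2}\rho^{1/2})$ in total.

On a pair of squares with $\Delta>\rho$ we insert Lemma \ref{gram}, and replace the factor $W|\xi'-\xi|^{-1/2}$ by its value at the two centres. The error in each term is
\begin{align*}
O\big(L^{-1/2}\rho^2\rho^{-3/2}+L^{-1}\rho^{-1}\big)=O\big(L^{-1/2}\rho^{1/2}\big),
\end{align*}
which again gives $O(Y^2J^2L^{-1/2}\rho^{1/2})$ in total. The value at the centres is $O(\rho^{-1/2})$, and it is zero unless their vertical distance is at most $\Delta$.

We are left with $O(\rho^{-8}Y^2\rho^{-2})$ sums $\sum\alpha_\gamma\overline{\alpha_{\gamma'}}e(L\Phi(v_\gamma,v_{\gamma'}))$ over pairs of $J^{-1/2}$-separated sets, each with a factor $O(L^{-1/2}\rho^{-1/2})$. After complex conjugation we may assume that the second square lies to the right of the first. A dilation by $2/\Delta\geq1$, followed by a translation, takes the two centres to the centres of $U$ and $U'$, for some $|\nu|\leq2$. It takes the squares into $U$ and $U'$, and it turns $L\Phi$ into $\lambda\Phi$ with $\lambda=L\Delta/2\in[J^{1/2},J^2]$. Theorem \ref{vino}, with $B=J^{1/2}$ and $K=4$, bounds each sum by $O(J^{2-\eta/2})=O(J^2\rho^{12})$. Altogether these sums contribute $O(Y^2J^2L^{-1/2}\rho^{3/2})$, and the proposition follows.
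\end{proof}

\section{The twisted orbit integral}

We now fold the integral in Theorem \ref{thmB} into $\F$. By complex conjugation it is enough to consider
\begin{align*}
\mathcal I=\int_0^\ell F\big(gu_\kappa(x)a(1/T)\big)e(Tx)\,dx.
\end{align*}

\begin{prop}\label{fold}
Let $F,g,\kappa,\ell$ be as in Theorem \ref{thmB}, and suppose that $T=JL$ with $4\leq J\leq L\leq J^2$. Then
\begin{align*}
\mathcal I=O\Big(Y(g)\|F\|_{H^2}\big(J^{-1}+L^{-1/2}J^{-\eta_1}\big)^{1/2}+\|F\|_{L^\infty}J^{-1}\Big),
\end{align*}
where the implied constant depends only on $\Gamma$.
\end{prop}

\begin{proof}
We use the notation of Section \ref{counting}. By \eqref{comm},
\begin{align}\label{Irescaled}
\mathcal I=\frac1J\int_0^{\ell J}F\big(ga(1/J)u(t)a(1/L)\big)e(Lt)\,dt.
\end{align}
Let $V^+=[-\frac34,\frac34]\times[\frac34,\frac94]$. For $v\in V^+$ and $|x|\leq\frac14$ we have $|\theta_v(x)|<2$, and we define
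\begin{align*}
\vartheta_v(x)=\int_0^{\theta_v(x)}\frac{ds}{1-\kappa J^{-2}s^2}.
\end{align*}
The function $s(t)=u(t)0$ satisfies $s'=1-\kappa J^{-2}s^2$ and $s(0)=0$. Thus $u(\vartheta_v(x))0=\theta_v(x)$. It follows that the matrix $u_0(-x)\tau_vu(\vartheta_v(x))$ fixes $0$, so it is lower triangular. Conjugation by $a(L)$ divides its off-diagonal entry by $L$. Hence
\begin{align}\label{bruhat}
\tau_vu\big(\vartheta_v(x)\big)a(1/L)=u_0(x)a(1/L)k(v,x),
\end{align}
where $k(v,x)\in G$ and its derivatives of order $\leq2$ in $v$ are bounded by an absolute constant. The function $L(\vartheta_v(x)-\theta_v(x))$ obeys the same bounds, because $L\leq J^2$.

Replacing $t$ by $t+\vartheta_v(x)$ in the integrand of \eqref{Irescaled} changes $\mathcal I$ by $O(\|F\|_{L^\infty}/J)$. We make this replacement and average over $v\in V$ and $x$ with the probability measure $\varrho(v)\omega(x)\,dv\,dx$. Since $ga(1/J)u(t)=p(t,v)\tau_v$, we get from \eqref{bruhat} that $\mathcal I=\mathcal I'+O(\|F\|_{L^\infty}/J)$, where
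\begin{align*}
\mathcal I'=\frac1J\int_{\{p\in\RR:\ t(p)\leq\ell J\}}e\big(Lt(p)\big)\int_\R\omega(x)\,\widetilde F\big(p,x,v(p)\big)\,e\big(L\theta_{v(p)}(x)\big)\,dx\,dp
\end{align*}
and
\begin{align*}
\widetilde F(p,x,v)=F\big(pu_0(x)a(1/L)k(v,x)\big)\,e\big(L(\vartheta_v(x)-\theta_v(x))\big).
\end{align*}

Next we separate the variable $v$ in $\widetilde F$. We multiply by a fixed smooth function of $v$ which equals one on $V$ and is supported in the interior of $V^+$. Expanding the product in a Fourier series of period two, we obtain
\begin{align*}
\widetilde F(p,x,v)=\sum_{\mathbf j\in\Z^2}F_{\mathbf j}(p,x)e(\mathbf j\cdot v/2),\qquad v\in V.
\end{align*}
The series converges absolutely, uniformly for $p$ in compact sets, and each $F_{\mathbf j}$ is left $\Gamma$-invariant in $p$. For fixed $x$ and $v$, the $v$-derivatives of $\widetilde F$ of order $\leq2$ are bounded linear combinations of right translates of the derivatives of $F$ of order $\leq2$. Right translation preserves the norm in $L^2(\Gamma\backslash G)$. Hence Parseval's formula shows that the numbers
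\begin{align*}
N_{\mathbf j}=\Big(\int_\F\int_\R\omega(x)|F_{\mathbf j}(p,x)|^2\,dx\,dp\Big)^{1/2}
\end{align*}
satisfy $\sum(1+|\mathbf j|)^4N_{\mathbf j}^2\ll\|F\|_{H^2}^2$. In particular
\begin{align}\label{Nj}
\sum_{\mathbf j\in\Z^2}N_{\mathbf j}\ll\|F\|_{H^2}.
\end{align}

We now fold $\RR$ into $\F$. This gives
\begin{align*}
\mathcal I'=\frac1J\sum_{\mathbf j\in\Z^2}\int_\F\int_\R\omega(x)F_{\mathbf j}(p,x)S_{\mathbf j}(p,x)\,dx\,dp,\qquad
S_{\mathbf j}(p,x)=\sum_\gamma\alpha_\gamma e\big(L\theta_{v_\gamma}(x)\big).
\end{align*}
Here $\gamma$ runs over the sheets over $p$. The coefficient $\alpha_\gamma$ equals $e(Lt(\gamma p)+\mathbf j\cdot v_\gamma/2)$ if $t(\gamma p)\leq\ell J$, and is zero otherwise. Note that it does not depend on $x$. By Lemma \ref{sheets}$(i)$, Proposition \ref{meansquare} applies for each $p$ with $Y=O(Y(g))$ and $E=E(p)$. We integrate over $p$, using Lemma \ref{sheets}$(ii)$ and the fact that $\F$ has finite measure. Thus
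\begin{align*}
\int_\F\int_\R\omega(x)|S_{\mathbf j}(p,x)|^2\,dx\,dp\ll Y(g)^2\big(J+L^{-1/2}J^{2-\eta_1}\big),
\end{align*}
uniformly in $\mathbf j$. The Cauchy-Schwarz inequality and \eqref{Nj} complete the proof.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmB}]
For bounded $T$ the assertion is trivial. Otherwise define $\delta_0>0$ by
\begin{align}\label{delta0}
\frac13+2\delta_0=\frac1{3-2\eta_1},
\end{align}
and apply Proposition \ref{fold} with $J=T^{1/3+2\delta_0}$ and $L=J^{2-2\eta_1}$. Then $JL=T$ and $L^{-1/2}J^{-\eta_1}=J^{-1}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We lift the given form to $\Gamma\backslash G$. In the holomorphic case put $F(p)=(ci+d)^{-k}f(pi)$, where $(c,d)$ is the lower row of $p$. In the other cases fix $y_0>0$ with $K_{s-1/2}(2\pi y_0)\neq0$, and put $F(p)=\phi(p(iy_0))$. Let $T=|n|$, which we may assume to be large. By \eqref{hol} or \eqref{maass},
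\begin{align}\label{coeff}
|c_n|\ll T^{1/2}\Big|\int_0^1F\big(u_0(x)a(1/T)\big)e(-nx)\,dx\Big|.
\end{align}
The Fourier expansions at the cusps show that in all cases $F$ and its derivatives of order $\leq2$ are $O(Y(p)^{1/2})$.

Let $H=T^{1/3+2\delta_0}$. Fix a smooth function $\chi$ which equals one on $[0,1]$ and zero on $[2,\infty)$, and put
\begin{align*}
F_H(p)=F(p)\chi\big(\Y_\Gamma(pi)/H\big).
\end{align*}
Where $\Y_\Gamma$ is large it agrees locally with one of the functions $\Im A_j\gamma z$. Hence the cutoff is smooth, and its derivatives of order $\leq2$ are bounded independently of $H$. It follows that $\|F_H\|_{H^2}\ll(\log H)^{1/2}$ and $\|F_H\|_{L^\infty}\ll H^{1/2}$.

By Theorem \ref{thmB}, the contribution of $F_H$ to the integral in \eqref{coeff} is $O(H^{-1/2}(\log H)^{1/2})$. By Lemma \ref{excursion}, the contribution of $F-F_H$ is
\begin{align*}
\ll\sum_{j\geq0}(2^jH)^{1/2}(2^jH)^{-1}\ll H^{-1/2}.
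\end{align*}
Thus $c_n\ll T^{1/3-\delta_0}(\log T)^{1/2}$, and the theorem holds with any $\delta<\delta_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $F$ be the lift of $f$ used in the previous proof. It is bounded, together with its derivatives. The matrix $u_{-1}(x)$ acts as the rotation about $i$ through the angle $2x$, and a direct computation gives
\begin{align*}
F\big(u_{-1}(x)a(1/T)\big)=T^{-k/2}\Big(\frac{2T}{T+1}\Big)^k\sum_{m\geq0}b_m\Big(\frac{1-T}{1+T}\Big)^me^{i(2m+k)x}.
\end{align*}
Take $T=(2n+k)/(2\pi)$ with $n$ large. Then $\big(\frac{T-1}{T+1}\big)^n\gg1$, and hence
\begin{align*}
|b_n|\ll n^{k/2}\Big|\int_0^\pi F\big(u_{-1}(x)a(1/T)\big)e(-Tx)\,dx\Big|.
\end{align*}
We split the integral into four parts of equal length and apply Theorem \ref{thmB} with $\kappa=-1$ to each.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Let $F^{(4)}$ be the fourth derivative of $F$ along the flow $u_0$. By the Euler-Maclaurin formula, the difference between the sum and the integral is
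\begin{align*}
O\big(\|F\|_{C^3}\big)+\sum_{m\neq0}\frac1{(2\pi m)^4}\int_0^NF^{(4)}\big(pu_0(t)\big)e(mt)\,dt.
\end{align*}
Put $F_m(h)=F^{(4)}(ha(|m|))$, $g=pa(N)$ and $T=|m|N$. The last integral equals
\begin{align*}
N\int_0^1F_m\big(gu_0(x)a(1/T)\big)e(\pm Tx)\,dx.
\end{align*}
Since $\|F_m\|_{H^2}+\|F_m\|_{L^\infty}\ll m^2\|F\|_{C^6}$, Theorem \ref{thmB} bounds it by $O(m^2\|F\|_{C^6}N^{5/6-\delta_0})$. It remains to sum over $m$.
\end{proof}

\begin{remark}
Theorem \ref{thmB} also holds for functions which satisfy $F(\gamma p)=\psi(\gamma)F(p)$ with a unitary character $\psi$ of $\Gamma$, uniformly in $\psi$. In the proof of Proposition \ref{fold} the factor $\psi(\gamma)$ is simply included in $\alpha_\gamma$.
\end{remark}

\begin{remark}\label{value}
For $K=4$ the parameters in the proof of Theorem \ref{vino} are $r=8$, $M=96$, $D=288$ and $N=110592$. The minors $\mathcal J$ have degree at most $DM$. Thus \eqref{eta} gives $\eta>1.9\cdot10^{-18}$, and \eqref{delta0} gives $\delta_0\geq\eta/432>10^{-21}$.
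\end{remark}

\end{document}
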